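\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Finite simple groups as quotients of a group with property $(\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A group $\Ga$ with a finite generating set $S$ has {\bf property $(\tau)$} if the Cayley graphs $Cay(F;S)$ of all its finite quotients $F$ form a family of expanders. It is a {\bf mother group} for a family of finite groups if it maps onto each of them.

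Our aim is the following.

\begin{thm}\label{main}
The non-abelian finite simple groups, other than the Suzuki groups ${}^2B_2(q)$ and the Ree groups ${}^2G_2(q)$, have a mother group with property $(\tau)$.
\end{thm}

The non-abelian finite simple groups are known to be uniform expanders (\cite{KLN}, \cite{Lu2}, \cite{BGT}). Ershov, Jaikin-Zapirain and Kassabov \cite{EJK} raised the question whether a single group with property $(\tau)$ accounts for this. They found a mother group with property $(T)$ for the groups of Lie type of rank at least two, and one with property $(\tau)$ for the alternating groups \cite[\S 9]{EJK}. This left the four families of rank one. Theorem \ref{main} settles two of them, $PSL_2(q)$ and $PSU_3(q)$.

The decisive family is $\{PSL_2(q)\}$. No group with property $(T)$ maps onto infinitely many of its members \cite[Theorem 9.7]{EJK}. Arithmetic lattices do not suffice either, since they give $PSL_2(p^e)$ only with $p$ or $e$ bounded. We use a ring of Krull dimension two. Write $x(r)=\mat1r01$ and $y(r)=\mat10r1$, and let $E_2(R)$ be the group generated by $x(R)$ and $y(R)$.

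\begin{thm}\label{tau}
Let $f\in\Z[t]$ be a non-zero multiple of
$$f_0=6t(t-1)(t-4)(4t-1),$$
and let $R=\Z[t,1/f]$. Then $E_2(R)$ is finitely generated and has property $(\tau)$.
\end{thm}

For $f=f_0$ this group maps onto $SL_2(q)$ for every $q$ prime to $6$. As far as we know, it is the first subgroup of $SL_2(\mathbb C)$ with a transcendental trace which is shown to have property $(\tau)$.

The proof has two halves. In \S 3 we treat the congruence quotients, using the idea of Lubotzky \cite{Lu2}. Drinfeld's theorem gives a spectral gap for a generating set whose size grows with $p$, and Selberg's theorem allows one to trade this set for a bounded one. (The same idea was recently applied to powers of $PSL_2(q)$ in \cite{LSh}.) The second half, which is the main point of the paper, says that there are essentially no other finite quotients.

\begin{thm}\label{csp}
Let $R$ be as in Theorem \ref{tau} and let $F$ be a finite quotient of $E_2(R)$. Then the map $E_2(R)\to F/Z(F)$ factors through $SL_2(R/I)$ for some ideal $I$ of finite index.
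\end{thm}

For rings of $S$-integers with infinitely many units this is a theorem of Mennicke \cite{Me} and Serre \cite{S1}. Over rings of higher dimension, congruence subgroups were used to prove property $(\tau)$ by Kassabov and Nikolov \cite{KN}, but for $SL_n$ with $n\ge3$. For $n=2$ and $R=\Z[t]$ the statement is far from true (cf.\ \cite{GMV}). Serre's argument uses the finiteness of $R/aR$, which fails in our case. We apply his basic identity only to certain matrices of degree one in $t$, and show that the resulting relations propagate. This is done in \S 4. In \S 5 we obtain $PSU_3(q)$ from three copies of $E_2(R)$ and deduce Theorem \ref{main}.

Our method does not reach the groups ${}^2B_2(q)$ and ${}^2G_2(q)$, and for these two families the question of \cite{EJK} remains open.

\section{Almost invariant vectors}

All representations are unitary. For a finite group $G$ and a subset $S$, we write $I(\alpha,G,S)$, essentially as in \cite{Lu2}, if
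$$\|gv-v\|\le\alpha\max_{s\in S}\|sv-v\|$$
for every representation $V$ of $G$, every $v\in V$ and every $g\in G$. Note that $\max_g\|gv-v\|$ lies between $\dist(v,V^G)$ and $2\dist(v,V^G)$. A group $\Ga=\langle S\rangle$ has property $(\tau)$ if and only if $I(\alpha,F,S)$ holds with one $\alpha$ for all its finite quotients $F$ \cite[Theorem 4.3.2]{Lu1}. In particular, the property passes to finite direct products.

For a subgroup $X\le G$ let $P_X$ be the orthogonal projection onto $V^X$. For two subgroups, let $c(G;X,Y)$ be the maximum of $\|P_XP_Y\|$ over the non-trivial irreducible representations of $G$.

\begin{prop}\label{basic}
{\rm (i)} If $c=c(G;X,Y)<1$, then $I(\frac4{1-c},G,X\cup Y)$ holds.

Let now $F$ be a perfect finite group, and let $G$ be its quotient by a central subgroup. We use the same letters for subsets of $F$ and for their images in $G$.

{\rm (ii)} $I(\alpha,G,S)$ implies $I(6\alpha\sqrt{|S|},F,S)$.

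{\rm (iii)} $c(F;X,Y)^2\le c(G;X,Y)+1/d$, where $d$ is the least dimension of a non-trivial representation of $F$.
\end{prop}

\begin{proof}
For $v\perp V^G$ we have
$$(1-c)\|v\|\le\|v-P_XP_Yv\|\le\|v-P_Xv\|+\|v-P_Yv\|,$$
which gives (i).

Let $V$ be a non-trivial irreducible representation of $F$, so that $\dim V\ge2$. Then $V\otimes\bar V$ is a representation of $G$ whose invariant vectors form a line. For a unit vector $v$, the component of $v\otimes\bar v$ on this line has norm $(\dim V)^{-1/2}$. Since $|\langle v,v'\rangle|^2=\langle v\otimes\bar v,v'\otimes\bar v'\rangle$, we get (iii). Also, if $S$ moves $v$ by at most $\delta$, then it moves $v\otimes\bar v$ by at most $2\delta$, so $2\alpha\delta\ge1/\sqrt2$. Hence $\sum_{s\in S}\|sv-v\|^2\ge\|v\|^2/9\alpha^2$ in every representation of $F$ without invariant vectors, and (ii) follows.
\end{proof}

We will also need a criterion which goes back to Dymara and Januszkiewicz.

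\begin{thm}[{\cite[Theorem 1.2]{EJ}}]\label{angle}
For every $c<\frac12$ there is $\alpha$ with the following property. If a finite group $G$ is generated by subgroups $X_1,X_2,X_3$, and $c(\langle X_i,X_j\rangle;X_i,X_j)\le c$ for $i\ne j$, then $I(\alpha,G,X_1\cup X_2\cup X_3)$ holds.
\end{thm}

\section{$SL_2$: The congruence quotients}

Recall that $SL_2(A)=E_2(A)$ for a finite commutative ring $A$. We start from two results of the theory of automorphic forms.

\begin{thm}[Selberg \cite{Se}; see {\cite[Chap.\ 4]{Lu1}}]\label{selberg}
There is $\alpha_0$ such that $I(\alpha_0,SL_2(\Z/N),\{x(1),y(1)\})$ holds for all $N$.
\end{thm}

Let $\mathcal T$ be the $(p+1)$-regular tree of $SL_2(\F_p((1/t)))$, and let $\mathcal A$ be its adjacency operator. For a congruence subgroup $\Delta$ of $SL_2(\F_p[t])$, let $L^2(\Delta\backslash\mathcal T)$ be the space of $\Delta$-invariant functions on the vertices for which $\|\Phi\|^2=\sum_{\xi\in\Delta\backslash\mathcal T}|\Phi(\xi)|^2/|\Delta_\xi|$ is finite.

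\begin{thm}[Drinfeld \cite{Dr}, Morgenstern \cite{Mo}]\label{drinfeld}
On the orthogonal complement in $L^2(\Delta\backslash\mathcal T)$ of the functions which are constant on each side of the bipartition, $\|\mathcal A\|\le2\sqrt p$.
\end{thm}

Following Morgenstern's use of this theorem, we apply it to functions supported on a few orbits. Let $V_k$ be the space of polynomials in $\F_p[t]$ of degree at most $k$.

\begin{prop}\label{modp}
Let $\psi\in\F_p[t]$ with $\psi(0)\ne0$, let $G=SL_2(\F_p[t]/\psi)$, and let $k\ge0$. Then
$$c\bigl(G;x(V_k),y(tV_k)\bigr)\le\frac{k+2}{(k+1)\sqrt p}.$$
\end{prop}

\begin{proof}
Let $\Delta$ consist of the matrices in $SL_2(\F_p[t])$ which are upper unitriangular modulo $t$. It maps onto $G$, and the kernel is a congruence subgroup. By \cite[II.1.6]{S2}, the vertices $\xi_n$ $(n\in\Z)$ of the standard line in $\mathcal T$ have stabilizers
$$\Delta_n=x(V_n),\qquad\Delta_{-1-n}=y(tV_n)\qquad(n\ge0).$$
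Each $\Delta_n$ fixes the neighbor of $\xi_n$ pointing away from the edge $\xi_{-1}\xi_0$, and is transitive on the other $p$ neighbors. Two of the $\xi_n$ are equivalent under $SL_2(\F_p[t])$ only if their indices are opposite, and then their stabilizers in $\Delta$ have different orders. So the line is a fundamental domain for $\Delta$.

Let $V$ be a non-trivial irreducible representation of $G$, and let $v,v'\in V$ be unit vectors fixed by $\Delta_k$ and $\Delta_{-1-k}$ respectively. Define a $\Delta$-equivariant function $\Phi\colon\mathcal T\to V$ by
$$\Phi(\xi_n)=(k+1-n)p^{(n+1)/2}v,\qquad\Phi(\xi_{-1-n})=(k+1-n)p^{(n+1)/2}v'$$
for $0\le n\le k$, and by zero on the other orbits. Its coordinates are invariant under the kernel of $\Delta\to G$ and orthogonal to the $\Delta$-invariant functions. So Theorem \ref{drinfeld} gives
$$\sum_n\frac{2\operatorname{Re}\langle\Phi(\xi_n),\Phi(\xi_{n+1})\rangle}{|\Delta_n\cap\Delta_{n+1}|}\le2\sqrt p\sum_n\frac{\|\Phi(\xi_n)\|^2}{|\Delta_n|}.$$
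After division by $2\sqrt p$, this reads
$$\sqrt p\,(k+1)^2\operatorname{Re}\langle v,v'\rangle+2\sum_{j=1}^kj(j+1)\le2\sum_{j=1}^{k+1}j^2,$$
which is the required bound.
\end{proof}

We next pass from characteristic $p$ to arbitrary characteristic. Hensel's lemma was used for a similar purpose, over a fixed number ring, by Varj\'u in the appendix to \cite{BK}. Here the bound must not depend on the degree of the ring.

\begin{prop}\label{lift}
Let $A$ be a finite ring generated by a unit $t$. Assume that the least prime factor $p$ of its characteristic $N$ is at least $5$. Put $X=\langle x(1)\rangle$ and $Y=\langle y(t)\rangle$. Then
$$c(SL_2(A);X,Y)^2\le\min(9/10,\,6/p).$$
\end{prop}

\begin{proof}
The bound passes to quotients, so we may take $A=\Z[t]/(N,t^n-1)$. The groups $SL_2(A)$, $X$ and $Y$ are the products of their components at the primes dividing $N$. In an irreducible representation, $P_XP_Y$ is the corresponding tensor product. So we may assume that $N=p^\nu$.

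Put $\bar A=A/pA$ and $G=SL_2(\bar A)$, and let
$$\la=\frac4p,\qquad z=\frac2{p-1},\qquad\eta=\la+(1-\la)z\le\min(9/10,\,6/p).$$
We show by induction on $\nu$ that $\|P_XP_Y\|^2\le\eta$ in every non-trivial irreducible representation $\rho$. For $\nu=1$, Proposition \ref{modp} with $k=0$ gives the better bound $\la$. For $\nu\ge2$ we may assume that $\rho$ is non-trivial on the kernel $L\cong\mathfrak{sl}_2(\bar A)$ of reduction modulo $p^{\nu-1}$. Then $\rho$ has no $L$-fixed vectors.

The operator $(P_XP_Y)^\ell$ is the mean of $\rho(x_1y_1\cdots x_\ell y_\ell)$, where $x_i\in X$ and $y_i\in Y$ are independent and uniform. Replace $x_i$ by $x_i\,x(p^{\nu-1}c_i)$, with independent uniform $c_i\in\F_p$. The distribution does not change. The product is multiplied on the left by the element $\sum c_i\Ad(g_i)E$ of $L$, where $E=\mat0100$ and $g_i$ is the image of $x_1y_1\cdots x_i$ in $G$. If the vectors $\Ad(g_i)E$ span $\mathfrak{sl}_2(\bar A)$ over $\F_p$, then the mean over the $c_i$ is zero. Therefore
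\begin{equation}\label{bad}
\|(P_XP_Y)^\ell\|\le\sum_{\varphi\ne0}\operatorname{Prob}(g_1,\dots,g_\ell\in Z_\varphi),
\end{equation}
where $\varphi$ runs over the $\F_p$-linear functionals on $\mathfrak{sl}_2(\bar A)$, and $Z_\varphi=\{g\in G:\varphi(\Ad(g)E)=0\}$.

If $g$ has first column $(a,c)$, then $\Ad(g)E=\mat{-ac}{a^2}{-c^2}{ac}$. As $p$ is odd, $\varphi(\Ad(g)E)$ is a non-zero quadratic form on the $\F_p$-space $\bar A^2$. It vanishes on at most a fraction $2/p$ of this space. The unimodular pairs have density at least $\prod(1-p^{-2\deg\pi})=1-1/p$, the product being over all monic irreducible $\pi\in\F_p[t]$. So $Z_\varphi$ has density at most $z$ in $G$.

We finish with the usual estimate for a walk on an expander. Let $G$ act on $\ell^2(G)$ by right translations. Put $T=P_XP_YP_X$, let $\Pi$ be the projection onto the constants, and let $\chi$ be multiplication by $1_{Z_\varphi}$. Since $Z_\varphi X=Z_\varphi$, the operator $\chi$ commutes with $P_X$. Hence the probability in \eqref{bad} is the value of $(\chi T\chi)^{\ell-1}1_{Z_\varphi}$ at the identity. We have $0\le T\le\la+(1-\la)\Pi$ and $\|\chi\Pi\chi\|\le z$, so this value is at most $|G|^{1/2}\eta^{\ell-1}$. Letting $\ell\to\infty$ in \eqref{bad}, we see that the spectral radius of $P_XP_Y$ in $\rho$ is at most $\eta$. This radius is $\|P_XP_Y\|^2$.
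\end{proof}

The subgroups $X$ and $Y$ have unbounded order, and we now remove this defect as in \cite{Lu2}.

\begin{thm}\label{congr}
There is an absolute constant $\alpha$ such that
$$I\bigl(\alpha,SL_2(A),\{x(1),y(1),x(1/t),y(t)\}\bigr)$$
holds for every $A$ as in Proposition \ref{lift}.
\end{thm}

\begin{proof}
The group $X$ lies in $\langle x(1),y(1)\rangle=SL_2(\Z/N)$. The group $Y$ lies in $\langle x(1/t),y(t)\rangle$, which is conjugate to $SL_2(\Z/N)$ by a diagonal matrix. By Theorem \ref{selberg}, a vector moved at most $\delta$ by the four elements is moved at most $\alpha_0\delta$ by $X\cup Y$. Now apply Propositions \ref{lift} and \ref{basic}(i).
\end{proof}

\section{$SL_2$: Proof of Theorems \ref{tau} and \ref{csp}}

\subsection{Steinberg relations}
Let $B$ be a commutative ring. Consider a group generated by two homomorphic images $x(B)$ and $y(B)$ of the additive group of $B$. For $a\in B^*$ put
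$$m(a)=y(-1/a)x(a)y(-1/a),\qquad w=m(1).$$
Then $m(-a)=m(a)^{-1}$ and $x(a)=y(1/a)m(a)y(1/a)$. Call $a$ {\bf good} if, for all $r\in B$,
\begin{equation}\label{st}
m(a)x(r)m(a)^{-1}=y(-r/a^2),\qquad m(a)y(r)m(a)^{-1}=x(-a^2r).
\end{equation}
In this case we also have $m(a)=x(a)y(-1/a)x(a)$. In $SL_2(B)$ all units are good.

Let $a\in B$, and suppose that $z$ and $u=1+az$ are units, with $1/z$ good. Writing $a=u/z-1/z$, we get $x(a)y(z)=y(z/u)m(u/z)y(z/u-z)m(-1/z)$. By \eqref{st} this gives the familiar formula
\begin{equation}\label{ds}
x(a)y(z)=y(z/u)\,m(u/z)m(-1/z)\,x(a/u).
\end{equation}

For $\la\in B^*$ let $\theta_\la$ be the assignment $x(r)\mapsto x(\la r)$, $y(r)\mapsto y(r/\la)$. On $E_2(B)$ it is conjugation by $\operatorname{diag}(\la,1)$. The following identity underlies Serre's paper \cite{S1}. If $\gamma=\mat abcd\in SL_2(B)$, $u\in B^*$ and $u-1=az$, then
\begin{equation}\label{serre}
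\theta_u(\gamma)=y(-cz/u)\,\gamma\,x(bz).
\end{equation}

Let $St(B)$ be the group presented by the additivity of $x$ and $y$ and by the relations \eqref{st} for all $a\in B^*$. For $\nu=1$ the next proposition is well known from the theory of affine Kac--Moody groups (cf.\ \cite{Ti}). We include the proof.

\begin{prop}\label{pres}
For $B=(\Z/p^\nu)[t,t^{-1}]$, the kernel of $St(B)\to E_2(B)$ is central.
\end{prop}

\begin{proof}
Let $M$ be the subgroup generated by the $m(a)$, and let $T\le M$ consist of the products of an even number of them. An element of $T$ with image $\operatorname{diag}(\la,\la^{-1})$ acts as $\theta_{\la^2}$. So it is enough to show that the kernel lies in $T$.

Assume first that $\nu=1$, and write $k=\F_p$. Put $P=\langle x(k[t]),y(tk[t])\rangle$. Then $P=P'x(k)$, where $P'$ is generated by $x(tk[t])$ and by the groups $x(c)y(tk[t])x(-c)$ with $c\in k$. The identity $y(-c)=x(-1/c)m(1/c)x(-1/c)$ shows that $w$ normalizes $P'$.

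Let $n\in M$. One of the groups $n^{-1}x(k)n$ and $n^{-1}y(k)n$ lies in $P$. In the first case $wx(k)n\subseteq wnP$. In the second case we use $wx(c)=x(-1/c)\,wm(c)\,y(1/c)$ for $c\ne0$. Either way $wPn\subseteq PMP$. The automorphism $x(r)\mapsto y(tr)$, $y(r)\mapsto x(r/t)$ preserves $P$ and $M$ and sends $w$ to $m(-1/t)$. So $PMP$ is stable under left multiplication by $P$, $w$ and $m(-1/t)$. These generate $St(B)$, and the squares of the last two are central elements of $M$. Hence $St(B)=PMP$.

The images of $x(k[t])$ and $y(tk[t])$ generate their free product, as one sees from the tree in \S 3. So $P$ embeds in $E_2(B)$, and its image contains no monomial matrix other than $1$. If $gng'$ is in the kernel, with $g,g'\in P$ and $n\in M$, it follows that $n$ maps to $1$. Then $n$ is a central element of $T$, and $gg'=1$.

For general $\nu$, let $T_1$ consist of the elements of $T$ whose image is $\equiv1\pmod p$, and put $Q=y(pB)T_1x(pB)$. By \eqref{ds}, $y(-z)Qy(z)\subseteq Q$ for $z\in B^*$. The same then holds for all $z\in B$, since the units generate $B$ additively. In particular $x(pB)y(pB)\subseteq Q$. So $Q$ is a subgroup normalized by $y(B)$ and $w$, and hence is normal. The group $St(B)/Q$ is a quotient of $St(B/pB)$. By the case $\nu=1$, an element of the kernel lies in $TQ=y(pB)Tx(pB)$. Its image in $E_2(B)$ is trivial, so it lies in $T$.
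\end{proof}

\subsection{Reductions and two lemmas}
Let $R$ be as in Theorem \ref{tau}, and let $\Ga=E_2(R)$. The ring $R$ is generated by the squares of the units $2,3,t,t-1,f$ and by their inverses. So $\Ga$ is generated by $x(1)$, $y(1)$ and five diagonal matrices. It is perfect, since $\theta_4(x(r))x(-r)=x(3r)$ and $\theta_4$ is inner.

Every subgroup of finite index in $\Ga$ contains a characteristic one. Moreover, a perfect group modulo its center has trivial center. So Theorem \ref{csp} reduces to the following statement.

\medskip
{\it Let $F\neq 1$ be a finite quotient of $\Ga$ with trivial center, on which every $\theta_\la$, $\la\in R^*$, induces an automorphism. Then $F$ is a congruence quotient.}
\medskip

We keep the letters $x,y,m,w$ for the images in $F$, and regard $F$ as a subgroup of $\operatorname{Aut}(F)$. The set $I=\{r\in R:x(r)=1\text{ in }F\}$ is an additive subgroup stable under $R^*$, and hence an ideal. The ring $A=R/I$ is finite and is generated by the unit $t$. Let $N$ be its characteristic, which is prime to $6$. We view $x$ and $y$ as defined on $A$.

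By \cite{S1}, every finite quotient of $SL_2(\Z[1/6])$ is a congruence quotient. In $SL_2(\Z/NN')$, the kernel of reduction modulo $N$ is the normal closure of $x(N)$. Hence
\begin{equation}\label{K}
K=\langle x(1),y(1)\rangle\le F\ \text{ is a quotient of }SL_2(\Z/N).
\end{equation}

Let $\La$ be the group of those $\la\in A^*$ for which $\theta_\la$ defines an automorphism of $F$. It contains the image of $R^*$. Since $m(\la a)=\theta_\la m(a)\theta_\la^{-1}$, the good units of $A$ form a union of cosets of $\La$, including $\La$ itself. If $a$ is good, then $a^2\in\La$.

\begin{lem}\label{fix}
Let $u\in\La$ with $u-1\in A^*$. If $\theta_u$ fixes both $\sigma\in F$ and $x(b)\sigma x(-b)$, then $\sigma$ commutes with $x(b)$. The same holds with $y$ in place of $x$.
\end{lem}

\begin{proof}
We have $x(ub)\sigma x(-ub)=x(b)\sigma x(-b)$. So $\sigma$ commutes with $x((u-1)b)$, and hence with $x(u^i(u-1)b)$ for all $i$. As $A$ is finite, $(u-1)^{-1}\in\Z[u]$. For $y$, replace $u$ by $1/u$.
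\end{proof}

The next lemma explains the choice of $f_0$.

\begin{lem}\label{key}
Let $v\in\{t,1/t\}$, $s=1-v$ and $u=1+3/s$, so that $u$ and $u-1$ are units of $R$. Let $\omega\equiv1\pmod N$ be a power of $4$, and put $n=(1-\omega)/3\in N\Z$. If $\gamma=\mat abcd\in\Ga$ and $a=1+ns$, then $\theta_u$ fixes the image of $y(-c)\gamma x(-b)$ in $F$.
\end{lem}

\begin{proof}
We have $u/\omega-1=az$, where $z=3/(\omega s)\in R$. Modulo $I$ we have $u/\omega\equiv u$ and $z\equiv u-1$. So by \eqref{serre}, the image of $\theta_u(\gamma)$ in $F$ is that of $y(c/u-c)\,\gamma\,x(ub-b)$, which is the assertion.
\end{proof}

\subsection{Step 1: we may assume that $N$ is a prime power}
Let $N=N_1N_2$, with coprime $N_1,N_2>1$. Take $v,s,u,\omega,n$ as in Lemma \ref{key}, with $\omega>1$. Write $n=bc$, where $b$ is divisible by $N_2$ and prime to $N_1$, and $c$ is divisible by $N_1$ and prime to $N_2$. Put $\xi=x(bs)$, $\eta=y(c)$ and $\sigma=\eta^{-1}\xi\eta\xi^{-1}$.

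Lemma \ref{key}, applied to $x(bs)y(c)$, shows that $\theta_u$ fixes $\sigma$. Replacing $\omega$ by $\omega^2$ multiplies $n$ by $1+\omega\equiv2\pmod N$, and this factor may be put into either $b$ or $c$. So $\theta_u$ also fixes
$$\eta^{-1}\xi^2\eta\xi^{-2}=\sigma\cdot\xi\sigma\xi^{-1}\quad\text{and}\quad\eta^{-2}\xi\eta^2\xi^{-1}=\eta^{-1}\sigma\eta\cdot\sigma.$$
By Lemma \ref{fix}, $\sigma$ commutes with $\xi$ and $\eta$. Since $\xi^{N_1}=\eta^{N_2}=1$, we get $\sigma=1$.

Thus $y(N_1)$ commutes with $x(N_2(1-v))$. By \eqref{K} it commutes with $x(N_2)$, and so with $x(N_2t^{\pm1})$. The same holds with $N_1$ and $N_2$ interchanged. Applying powers of $\theta_t$, we find that the groups
$$K_i'=\langle x(N_2t^i),y(N_2t^{-i})\rangle,\qquad K_j''=\langle x(N_1t^j),y(N_1t^{-j})\rangle$$
commute whenever $|i-j|\le1$.

The element $m(t^i)\in K_i'K_i''$ interchanges $K_{i-1}'$ and $K_{i+1}'$. Its factor in $K_i''$ centralizes both of them, so its factor in $K_i'$ interchanges them as well. Hence $F'=\langle K_i':i\in\Z\rangle$ is generated by $K_0'$ and $K_1'$. Likewise $F''=\langle K_i'':i\in\Z\rangle$ is generated by $K_0''$ and $K_1''$. So $F'$ and $F''$ commute, and $F=F'\times F''$ because the center is trivial. Both factors satisfy our assumptions, with smaller $N$. If both are congruence quotients, then so is $F$.

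From now on $N=p^\nu$, with $p\ge5$.

\subsection{Step 2: every $\beta\in(\Z/N)^*$ is good}
Let $\tau\in K$ be the image of $\operatorname{diag}(\beta,\beta^{-1})$, so that $m(\beta)=\tau w$. We must show that $\tau=\theta_{\beta^2}$. Take $v,s,u$ as in Lemma \ref{key}. We apply that lemma to two different lifts of $\tau$ to $SL_2(\Z)$.

By Dirichlet's theorem there is a prime $\ell>3$ with
$$\ell\equiv-1\pmod{2(p-1)},\qquad\ell\equiv\pm\beta\pmod N,\qquad\ell\not\equiv1\pmod p.$$
Then $(\ell-1)/2$ is prime to $p(p-1)$. So there is a power $\omega$ of $4$ with $\omega\equiv1\pmod{N^2}$ and $\omega\equiv4\pmod\ell$. The integer $n=(1-\omega)/3$ is divisible by $N^2$, and $1+n$ is divisible by $\ell$. Hence $\tau$ has a lift
$$\gamma_0=\begin{pmatrix}\pm\ell&N\\ n/N&\pm(1+n)/\ell\end{pmatrix}.$$
The matrix $\theta_v(\gamma_0)\gamma_0^{-1}$ has upper left entry $1+n-nv=1+ns$, and its off-diagonal entries lie in $NR$. So $\theta_u$ fixes
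$$\sigma=\theta_v(\tau)\tau^{-1}.$$

Next take a power $\omega>1$ of $4$ with $\omega\equiv1\pmod{N\ell}$. Raising $\omega$ to the power $\ell$ increases the $\ell$-adic valuation $e$ of $\omega-1$ by one. So we may assume that $\ell^e\equiv\ell\pmod N$. Then $(\omega-1)/3=ac$ with coprime integers $a=\pm\ell^e\equiv\beta$ and $c\equiv0\pmod N$. Let $\gamma_1\in SL_2(\Z)$ be a lift of $\tau$ with first column $(a,c)$. We have
$$\gamma_1x(s)\gamma_1^{-1}=\begin{pmatrix}1-acs&a^2s\\-c^2s&1+acs\end{pmatrix}.$$
So by Lemma \ref{key}, $\theta_u$ fixes $\tau x(s)\tau^{-1}x(-\beta^2s)$.

By \eqref{K}, $\tau$ conjugates $x(1)$ to $x(\beta^2)$. Hence $\theta_v(\tau)=\sigma\tau$ conjugates $x(v)$ to $x(\beta^2v)$, and
$$\tau x(s)\tau^{-1}x(-\beta^2s)=\tau x(-v)\tau^{-1}x(\beta^2v)=\sigma^{-1}\cdot x(-\beta^2v)\,\sigma\,x(\beta^2v).$$
By Lemma \ref{fix}, this element is trivial.

Thus $\tau$ multiplies the arguments of $x(1)$ and $x(t^{\pm1})$ by $\beta^2$. Since $w\tau w^{-1}=\tau^{-1}$, it multiplies those of $y(1)$ and $y(t^{\pm1})$ by $\beta^{-2}$. It follows that $\tau$ and $\theta_t(\tau)$ act in the same way on $x(1),y(1),x(t),y(1/t)$. These four elements generate $F$, because $m(t)w^{-1}=\theta_{t^2}$. So $\theta_t(\tau)=\tau$. Therefore $\tau$ acts as $\theta_{\beta^2}$ on all $x(t^i)$ and $y(t^i)$, as required.

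\subsection{Step 3: $1+pA\subseteq\La$}
For $a\in A^*$ put
$$\La(a)=\{\la\in\La:\theta_\la m(a)\theta_\la=m(a)\}.$$
This is a subgroup of $\La$, and it depends only on the coset $a\La$.

\begin{lem}\label{link}
Let $a\in A^*$.

{\rm (i)} If $z$ and $u=1+az$ lie in $\La$, then $u\in\La(a)$.

{\rm (ii)} Suppose that $a+1\in A^*$ and that $\La(a)$ generates the ring $A$. Suppose also that $\La(a)\cap\La(a+1)\cap\La(\frac{a+1}a)$ contains an element $u$ with $u-1\in A^*$. Then $a$ is good.
\end{lem}

\begin{proof}
(i) Here \eqref{ds} reads $x(a)y(z)=y(z/u)\theta_{u^2}x(a/u)$. Hence
\begin{align*}
m(a)&=y(-1/a)\,x(a)y(z)\,y(-u/a)=y(-1/au)\,\theta_{u^2}\,x(a/u)y(-u/a)\\
&=\theta_{u^2}m(a/u)=\theta_um(a)\theta_u.
\end{align*}

(ii) Put $b=(a+1)/a$ and $g=m(a)w$. Then
\begin{align*}
x(a)x(1)&=y(1/a)m(a)y(b)\,w\,y(1)=y(1/a)\,g\,x(-b)y(1)\\
&=y(1/a)\,g\,y(-1/b)\,m(-b)\,y(1/(a+1)).
\end{align*}
Comparing with $x(a+1)=y(\frac1{a+1})m(a+1)y(\frac1{a+1})$, we obtain
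$$m(a+1)m(b)=y(r_0)\,g\,y(-a^2r_0),\qquad r_0=\frac1{a(a+1)}.$$
Both $g$ and the left-hand side commute with $\theta_u$. So the additive group
$$J=\{r\in A:g\,y(a^2r)g^{-1}=y(r)\}$$
contains the unit $(1-1/u)r_0$. It is also stable under $\La(a)$, since $g$ commutes with $\theta_\la$ for $\la\in\La(a)$. Hence $J=A$, which is the first relation of \eqref{st}. The second one follows by applying $\theta_{-1}$, which takes $m(a)$ to $m(a)^{-1}$.
\end{proof}

We prove that $1+p^jA\subseteq\La$ by downward induction on $j\ge1$. The group $1+pA$ has odd order, so a good element of it lies in $\La$. Given the claim for $j+1$, it is enough to show that $1+cp^jt^k$ is good for all $c\in\Z$ and $k\ge0$. We use induction on $k$. The case $k=0$ is Step 2.

Let $k\ge1$ and $r=cp^jt^k$. Taking $z=1/(t-1)$, we have
$$u_r:=1+(1+r)z=\frac t{t-1}\Bigl(1+\frac rt\Bigr).$$
This lies in $\La$ by the induction on $k$. So $u_r\in\La(1+r)$ by Lemma \ref{link}(i). The same applies to $\pm r/2$ in place of $r$.

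For $a=1+r$ we have
$$a+1=2(1+r/2),\qquad(a+1)/a\in2(1-r/2)(1+p^{2j}A).$$
So the three groups in Lemma \ref{link}(ii) contain $u_r$, $u_{r/2}$ and $u_{-r/2}$ respectively. If $p^e$ is the exponent of $1+pA$, all three contain $u=(t/(t-1))^{p^e}$. The element $u-1\equiv(t-1)^{-p^e}\pmod p$ is a unit. Finally, $u_r\equiv1+1/(t-1)$ generates the ring $A/pA$, and so it generates $A$. By Lemma \ref{link}(ii), $a$ is good.

\subsection{Step 4: end of the proof of Theorem \ref{csp}}
Let $B=(\Z/N)[t,t^{-1}]$ and write $A=B/J$. We have $B^*=(\Z/N)^*\,t^{\Z}\,(1+pB)$. By Steps 2 and 3, every unit of $B$ has a good image in $A$. So $F$ is a quotient of $St(B)$. By Proposition \ref{pres}, and since its center is trivial, $F$ is a quotient of $E_2(B)$. The ring $B$ has dimension one, and we can now adapt Serre's argument.

Let $C$ be the image in $F$ of the kernel of $E_2(B)\to SL_2(A)$. We claim that $\theta_t$ fixes $C$ pointwise. Let $\gamma=\mat abcd$ be in this kernel. Multiplying $\gamma$ by an element of $x(J)$ or $y(J)$ does not change its image in $F$. So we may assume that $b\not\equiv0\pmod p$. Then $bJ$ has finite index in $B$, and $a$ is invertible modulo $bJ$.

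Let $k$ be a large prime. By the prime polynomial theorem for arithmetic progressions \cite[Chap.\ 4]{Ro}, there is a monic irreducible $a_0\in\F_p[t]$ of degree $k$ with $a_0(0)=-1$ and $a_0\equiv a$ modulo $bJ+pB$. Its roots have norm $1$ over $\F_p$. So $a_0$ divides $t^e-1$, where $e=(p^k-1)/(p-1)$. Every prime factor of $e$ is at least $k$, and so $e$ is prime to $p\,|A^*|$.

By Hensel's lemma, $a_0$ lifts to a divisor of $t^e-1$ in $B$. Multiplying it by a unit in $1+pB$, we obtain a divisor $a'$ of $t^e-1$ with $a'\equiv a\pmod{bJ}$. After multiplying $\gamma$ on the right by an element of $y(J)$, we may assume that $a=a'$. Now \eqref{serre} shows that $\theta_t^e$ fixes the image of $\gamma$, and hence so does $\theta_t$. This proves the claim.

Since $C$ is normal in $F$, it is also centralized by $\theta_tx(r)\theta_t^{-1}x(-r)=x((t-1)r)$ for all $r\in A$. So it is centralized by $x(A)$, and likewise by $y(A)$. Thus $C=1$, and $F$ is a quotient of $SL_2(A)$. This proves Theorem \ref{csp}. \qed

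\begin{proof}[Proof of Theorem \ref{tau}]
We saw that $\Ga$ is finitely generated and perfect. Let $F$ be a finite quotient. By Theorems \ref{csp} and \ref{congr}, $I(\alpha,F/Z(F),S)$ holds for $S=\{x(1),y(1),x(1/t),y(t)\}$. By Proposition \ref{basic}(ii), $I(12\alpha,F,S)$ holds.
\end{proof}

\section{Generation by $SL_2$: Proof of Theorem \ref{main}}

Property $(\tau)$ passes to finite direct products, and finite groups have it. So we may split the simple groups into finitely many families, and ignore finitely many groups. By the classification and the results of \cite{EJK} quoted in \S 1, only $PSL_2(q)$ and $PSU_3(q)$ need to be considered. Let $p$ be the characteristic of $\F_q$.

\medskip
\noindent{\bf The groups $PSL_2(q)$.} If $p\ge5$, then $\F_q$ has a generator over $\F_p$ which is not a root of $f_0$. So $E_2(\Z[t,1/f_0])$ maps onto $SL_2(q)$, and Theorem \ref{tau} applies.

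For $p=2,3$ use the finitely generated group $SL_2(\F_p[t,t^{-1}])$, which maps onto all $SL_2(p^e)$. By \cite{S1} its finite quotients are congruence quotients. Proposition \ref{modp} with $k=2$ gives the bound $4/(3\sqrt p)<1$ for a fixed pair of finite subgroups. So this group has property $(\tau)$ by Proposition \ref{basic}(i).

\medskip
\noindent{\bf The groups $PSU_3(q)$ with $p<200$.} Fix $p$. Let $\mathbf G$ be a special unitary group in three variables over $\F_p(t)$, attached to a separable quadratic extension in which the place $\infty$ splits. Then $\mathbf G(\F_p[t])$ is a lattice in $SL_3(\F_p((1/t)))$, and so it has property $(T)$. By Chebotarev's theorem there are inert primes of every large degree $e$. By strong approximation, the lattice maps onto $SU_3(p^e)$ for all large $e$. (See \cite{Ma} for these facts about lattices.)

\medskip
\noindent{\bf The groups $PSU_3(q)$ with $p>200$.} Let $R=\Z[t,1/f]$ with $f=200!\,f_0$. Take three copies $\Ga_i$ $(i\in\Z/3)$ of $E_2(R)$. Let $\Delta$ be the quotient of their free product obtained by identifying $x(r)\in\Ga_i$ with $y(r)\in\Ga_{i-1}$ for all $r\in R$ and all $i$. Denote by $X_i$ the image of $x(R)\le\Ga_i$. Then $\Delta$ is finitely generated, and $X_i$ and $X_{i+1}$ generate the image of $\Ga_i$.

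\begin{prop}
The group $\Delta$ has property $(\tau)$.
\end{prop}

\begin{proof}
Let $F\ne1$ be a finite quotient of $E_2(R)$. It is generated by the subgroups $\langle x(t^j),y(t^{-j})\rangle$. As in \eqref{K}, these are quotients of $SL_2(\Z/N)$, where now all prime factors of $N$ exceed $200$. A non-trivial representation of $SL_2(\Z/N)$ has dimension at least $100$, since the diagonal subgroup permutes the eigenvalues of $x(1)$. By Theorem \ref{csp} and Propositions \ref{lift} and \ref{basic}(iii),
$$c(F;x(R),y(R))^2\le\sqrt{6/200}+1/100<1/5.$$
So Theorem \ref{angle} applies, with $c=5^{-1/2}$, to the images of $X_1,X_2,X_3$ in every finite quotient of $\Delta$. Fix a finite generating set in each $\Ga_i$. By Theorem \ref{tau}, a vector moved at most $\delta$ by these sets is moved $O(\delta)$ by each $\Ga_i$, and in particular by each $X_i$. Hence it is moved $O(\delta)$ by $\Delta$.
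\end{proof}

It remains to map $\Delta$ onto $SU_3(q)$. Fix a surjection $R\to\F_q$. Choose $\mu\in\F_{q^2}$ with $\mu^{q+1}=-1$ and $\mu^6\ne-1$. On the space over $\F_{q^2}$ with basis $v_i$ $(i\in\Z/3)$, define a skew-Hermitian form by
$$\langle v_i,v_i\rangle=0,\qquad\langle v_i,v_{i+1}\rangle=\mu.$$
Its determinant is $\mu^3+\mu^{-3}\ne0$. The maps $z\mapsto z+r\langle z,v_i\rangle v_i$, $r\in\F_q$, form the group of unitary transvections at the isotropic point $v_i$. On the plane with basis $v_i,\mu v_{i+1}$, the transvections at $v_i$ and $v_{i+1}$ have matrices $x(r)$ and $y(r)$. They act trivially on its orthogonal complement. We thus get a homomorphism $\Delta\to SU_3(q)$ which takes $X_i$ onto the transvection group at $v_i$.

Let $\Omega$ be the set of isotropic points whose transvection group lies in the image. There are $q^3+1$ isotropic points in all. The line through two of them contains exactly $q+1$ isotropic points, and the two transvection groups generate a copy of $SL_2(q)$ containing all $q+1$ groups on this line. So $\Omega$ contains all isotropic points on the line through any two of its points. As $v_1,v_2,v_3$ are not collinear, $|\Omega|\ge q^2+q+1$.

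If some isotropic point were outside $\Omega$, the lines joining it to the points of $\Omega$ would be distinct. This would give $q^3\ge q|\Omega|$, which is impossible. So the image contains all unitary transvections, and these generate $SU_3(q)$. Theorem \ref{main} follows. \qed

\end{document}
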